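\documentclass[12pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Bethe-Sommerfeld property for potentials with a single period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $d=2,3$ or $4$ and let $V$ be a bounded real function on $\bR^d$ which has one non-zero period. We prove that the spectrum of
\[
H=-\Delta+V(x)
\]
contains a half-line, and that for small $V$ it has no gaps at all. Nothing is assumed about the dependence of $V$ on the other $d-1$ variables. In particular, the result applies to non-separable quasicrystals with a periodic axis.
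\end{abstract}

\section{Introduction}

\subsection{Preliminary remarks}

Consider in $L^2(\bR^d)$ the operator
\begin{equation}\label{H}
H=H_0+V(x),\qquad H_0=D^2,\quad D=-i\nabla,
\end{equation}
with a real $V\in L^\infty(\bR^d)$. According to the Bethe-Sommerfeld conjecture, $\Spec(H)$ contains a half-line if $d\ge2$ and $V$ has $d$ linearly independent periods. This was proved for $d=2$ by V.~Popov and M.~Skriganov \cite{PopSkr} and by B.~Dahlberg and E.~Trubowitz \cite{DahTru}, for $d=3$ by M.~Skriganov \cite{Skr}, and for smooth $V$ and $d\le4$ by B.~Helffer and A.~Mohamed \cite{HelMoh}; see also L.~Parnovski and A.~Sobolev \cite{ParSob}. The case of smooth $V$ and any $d\ge 2$ was settled by L.~Parnovski \cite{Par}.

Much less is known when there is no full lattice of periods. Yu.~Karpeshina and Y.-R.~Lee \cite{KarLee} found a half-line in the spectrum for planar limit-periodic potentials with very rapid periodic approximation. Yu.~Karpeshina, L.~Parnovski and R.~Shterenberg \cite{KPS} did so for quasi-periodic trigonometric polynomials with generic frequencies. Some hypothesis is needed: D.~Damanik, J.~Fillman and A.~Gorodetski \cite{DFG1} constructed, in every dimension, limit-periodic potentials with spectrum of measure zero.

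Potentials generated by quasicrystals, such as sums of bumps centered at the points of a cut-and-project set, belong to neither of the classes of \cite{KarLee,KPS}. For them a half-line was found in \cite{DFG2} in separable models, where the spectrum is a sum of one-dimensional Fibonacci spectra. Without separation of variables the structure of such spectra is an open problem; see the survey \cite{DEG}.

Here we answer the question about the half-line for all \emph{axial} quasicrystals, that is, those which are periodic along one axis and aperiodic across it. It turns out that only the period along the axis matters. We know of no earlier general result of this kind for potentials with fewer than $d$ periods.

\subsection{Main theorem (statement)}

We assume that for some $\ell>0$ and some unit vector $e$
\begin{equation}\label{per}
V(x+\ell e)=V(x)\qquad\text{for a.e. } x\in\bR^d.
\end{equation}

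\begin{theorem}\label{main}
Let $d\in\{2,3,4\}$ and let a real $V\in L^\infty(\bR^d)$ satisfy \eqref{per}.
\begin{enumerate}
\item[(i)] Then $\Spec(H)\supset[\lambda_0,\infty)$ with
\begin{equation}\label{thr}
\lambda_0=C\ell^{-2}\bigl(1+\ell^2\|V\|_\infty\bigr)^{\kappa_d+\delta},\qquad \kappa_2=\kappa_3=4,\quad\kappa_4=16.
\end{equation}
Here $\delta>0$ is arbitrary and $C=C(d,\delta)$.
\item[(ii)] There is $\epsilon_0=\epsilon_0(d)>0$ such that $\Spec(H)$ is a half-line whenever $\ell^2\|V\|_\infty\le\epsilon_0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Let $\Lambda\subset\bR^2$ be uniformly discrete, for instance the vertex set of a Penrose or an Ammann-Beenker tiling. Let $w_p$, $p\in\Lambda$, be uniformly bounded real functions on $\bR^3$ supported in a common ball, and
\[
V(x)=\sum_{p\in\Lambda}\sum_{n\in\bZ}w_p\bigl(x-(p,n\ell)\bigr).
\]
Then the spectrum of $-\Delta+V$ in $L^2(\bR^3)$ contains a half-line.
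\end{corollary}

\begin{remark}
\begin{enumerate}
\item[(i)] The theorem also covers the sum of two three-dimensional periodic potentials twisted by an arbitrary angle about a common period, and every realization of a bounded columnar disorder.
\item[(ii)] It fails for $d=1$. By \cite{DFG1} it also fails if \eqref{per} is weakened to limit-periodicity, even when the latter holds in all directions.
\item[(iii)] We prove nothing for $d\ge5$, nor for quasicrystals without any period, such as the Penrose tiling in the plane itself.
\end{enumerate}
\end{remark}

\subsection{Idea of the proof and the plan of the paper}

After a rotation and a scaling we may assume that $\ell e=e_1$. Then $H$ commutes with the translation $T=e^{iD_1}$, and there is one quasimomentum.

For a fully periodic operator, the number of Bloch eigenvalues below $\lambda$ does not depend on the quasimomentum if $\lambda$ lies in a gap. Following \cite{DahTru,Skr,HelMoh,ParSob}, one excludes this by finding a non-zero Fourier coefficient of the counting function. In our case the fiber operators have no discrete spectrum to count, but the Fourier coefficients still make sense. Let $\tau$ be the trace per unit volume, defined in Subsection~\ref{s-trace}. Let $P(\lambda)$ and $P_0(\lambda)$ be the spectral projections of $H$ and $H_0$ for $(-\infty,\lambda]$. For $\gamma\in\bZ$ put
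\begin{equation}\label{F}
F_\gamma(\lambda)=\tau\bigl(\cos(\gamma D_1)P(\lambda)\bigr),\qquad
F^0_\gamma(\lambda)=\tau\bigl(\cos(\gamma D_1)P_0(\lambda)\bigr).
\end{equation}

We show that $F_\gamma(\lambda)=0$ for all $\gamma\ne0$ if $\lambda\notin\Spec(H)$. On the other hand, for large $\lambda=\rho^2$ one of $F^0_1,F^0_2$ has size $\rho^{(d-1)/2}$. The variational principle gives $F_\gamma-F_\gamma^0=O(\rho^{d-2})$, which is enough only for $d=2$.

For $d=3,4$ we must resolve energy intervals much shorter than $\|V\|_\infty$. A perturbation series does not converge there, because the frequencies of $V$ may fill whole hyperplanes and may accumulate at $0$. We use an exact commutator identity instead. Its error term is quadratic in the commutators of the resolvent with functions of $D$, and these can be estimated with no information about the frequencies. This gives the following statement.

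\begin{theorem}\label{asym}
Let $d\in\{3,4\}$. In the framework of Subsection~\ref{s-trace}, suppose that the potentials have mean value $0$ and are bounded by $M$. Let $\lambda=\rho^2$, $\rho\ge4$ and $1\le M\le\rho^{1/2}$. Then
\begin{equation}\label{asymp}
|F_\gamma(\lambda)-F^0_\gamma(\lambda)|\le C(d)\,M^{4/3}\rho^{d-8/3}\log\rho,\qquad\gamma=1,2.
\end{equation}
\end{theorem}

In Section~\ref{s-red} we introduce the trace and deduce Theorem~\ref{main} from Theorem~\ref{asym}. The latter is proved in Section~\ref{s-proof}. Section~\ref{s-disc} is about the limits of the method.

\section{Reduction to a trace}\label{s-red}

\subsection{Hull and trace}\label{s-trace}

Let $\Omega$ be the closure of the set of translates of $V$ in the weak-$*$ topology of $L^\infty$. It is a compact metrizable space on which $\bR^d$ acts continuously, so it carries an invariant probability measure. We fix one and denote the expectation by $\bE$. The point $\omega\in\Omega$, regarded as a potential, is denoted by $V_\omega$. It has period $e_1$ and $\|V_\omega\|_\infty\le\|V\|_\infty$. Let $H_\omega=H_0+V_\omega$.

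\begin{proposition}\label{hull}
$\Spec(H_\omega)\subset\Spec(H)$ for every $\omega\in\Omega$.
\end{proposition}

\begin{proof}
Let translates $V_n$ of $V$ converge to $V_\omega$, and let $u\in L^2$. The functions $(V_n-V_\omega)u$ tend to $0$ weakly in $L^2$ and are dominated by $2\|V\|_\infty|u|$. By Rellich's theorem they tend to $0$ in the Sobolev space of order $-1$. The resolvents $(H_0+V_n-i)^{-1}$ are uniformly bounded from that space to $L^2$. Hence $H_0+V_n\to H_\omega$ in the strong resolvent sense. All $H_0+V_n$ have the spectrum $\Spec(H)$, and the spectrum cannot expand under such a limit.
\end{proof}

The following construction is standard; see \cite{Shu,LPV}. Let $\cN$ be the von Neumann algebra of bounded measurable families $A=(A_\omega)$ of operators in $L^2(\bR^d)$ which are covariant under translations. With $Q=[0,1)^d$, the formula
\[
\tau(A)=\bE\tr(1_QA_\omega1_Q)
\]
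defines a normal semifinite trace on $\cN$. The trace property holds because, by covariance,
\[
\tau(A^*A)=\sum_{n\in\bZ^d}\bE\|1_{Q+n}A_\omega1_Q\|^2_{\mathrm{HS}}=\tau(AA^*).
\]
We write $\|A\|_2^2=\tau(A^*A)$ and use freely the Cauchy-Schwarz inequality and the cyclicity of $\tau$. From now on the index $\omega$ is dropped, so $V$, $H$ and $P(\lambda)$ inside a trace or a norm stand for the corresponding families.

Define the \emph{mean value} $v$ and, by Bochner's theorem, a measure $\mu\ge0$ by
\[
v=\bE\int_QV_\omega\,dx,\qquad
\bE\int_QV_\omega(x+x')V_\omega(x')\,dx'=\int e^{i\theta\cdot x}\,d\mu(\theta).
\]
Then $\mu(\bR^d)\le\|V\|_\infty^2$. For bounded integrable $f$ we have
\begin{equation}\label{tr1}
\tau(f(D))=(2\pi)^{-d}\int f\,d\xi,\qquad\tau(f(D)V)=v\,\tau(f(D)),
\end{equation}
and for bounded continuous $f_i,g_i$
\begin{equation}\label{tr2}
\Bigl\|\sum_if_i(D)Vg_i(D)\Bigr\|_2^2=(2\pi)^{-d}\iint\Bigl|\sum_if_i(\xi+\theta)g_i(\xi)\Bigr|^2d\xi\,d\mu(\theta).
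\end{equation}
For Schwartz symbols these formulas follow by writing out the kernels. The general case follows by approximation; in \eqref{tr2} one first multiplies on the right by a compactly supported function of $D$ and at the end uses monotone convergence.

For $q\in\bR^d$ the map $\alpha_q(A)=e^{-iq\cdot x}Ae^{iq\cdot x}$ is an automorphism of $\cN$ preserving $\tau$, and
\[
\alpha_q(f(D))=f(D+q),\qquad\alpha_q(V)=V,\qquad\alpha_q(T)=e^{iq_1}T.
\]

Finally, let $\cN_1$ be the von Neumann subalgebra of all elements of $\cN$ commuting with $T$. It is invariant under $\alpha_q$. It contains $V$ and all bounded functions of $D$ and of $H$.

\subsection{Traces in a gap}

Put $N_0(\lambda)=\tau(P_0(\lambda))=c_d\lambda_+^{d/2}$.

\begin{proposition}\label{crude}
Let $\|V\|_\infty\le M$. Then $\tau(P(\lambda))\le N_0(\lambda+M)$, and for all $\gamma\in\bZ$
\begin{equation}\label{crudeeq}
|F_\gamma(\lambda)-F_\gamma^0(\lambda)|\le3\bigl(N_0(\lambda+M)-N_0(\lambda-M)\bigr).
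\end{equation}
\end{proposition}

\begin{proof}
A non-zero $u\in\Ran P(\lambda)$ satisfies $(H_0u,u)\le(\lambda+M)\|u\|^2$, so $P_0(\lambda+M)u\ne0$. Therefore the partial isometry $W\in\cN_1$ in the polar decomposition of $P_0(\lambda+M)P(\lambda)$ satisfies $W^*W=P(\lambda)$ and $WW^*\le P_0(\lambda+M)$.

Let $a=1$ or $a=1+\cos(\gamma D_1)$. This is a non-negative central element of $\cN_1$, so
\[
\tau(aP(\lambda))=\tau(aWW^*)\le\tau(aP_0(\lambda+M)).
\]
Exchanging $H$ and $H_0$ we get $\tau(aP(\lambda))\ge\tau(aP_0(\lambda-M))$. The same two bounds hold for $\tau(aP_0(\lambda))$. Subtracting the case $a=1$ from the other one gives \eqref{crudeeq}.
\end{proof}

\begin{proposition}\label{gap}
If $\lambda\notin\Spec(H)$, then $F_\gamma(\lambda)=0$ for all $\gamma\in\bZ\setminus0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{hull} a fixed neighborhood of $\lambda$ is free of the spectra of all $H_\omega$. Hence $P=P(\lambda)$ equals $f(H)$ for a continuous compactly supported $f$. The resolvent of $(D+q)^2+V_\omega$ is norm continuous in $q$, uniformly in $\omega$. So $\|\alpha_q(P)-P\|<1$ for small $q$.

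For such $q$ the partial isometry $W\in\cN_1$ in the polar decomposition of $\alpha_q(P)P$ satisfies $W^*W=P$ and $WW^*=\alpha_q(P)$. Since $W$ commutes with $T$ and $\tau(P)<\infty$, we have $\tau(T^\gamma\alpha_q(P))=\tau(T^\gamma P)$. Therefore
\[
\tau(T^\gamma P)=\tau\bigl(\alpha_q(T^\gamma P)\bigr)=e^{i\gamma q_1}\tau(T^\gamma\alpha_q(P))=e^{i\gamma q_1}\tau(T^\gamma P)
\]
for all small $q$. Thus $\tau(T^\gamma P)=0$ for $\gamma\ne0$, and $2\cos(\gamma D_1)=T^\gamma+T^{-\gamma}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By \eqref{tr1}, for $\gamma\ge1$
\[
F_\gamma^0(\rho^2)=\Bigl(\frac{\rho}{2\pi\gamma}\Bigr)^{d/2}J_{d/2}(\gamma\rho).
\]
Recall that
\[
J_{d/2}(s)=\sqrt{\frac2{\pi s}}\,\bigl(\cos(s-\varphi)+O(s^{-1})\bigr),\qquad\varphi=\frac{(d+1)\pi}4 .
\]
If $\cos(s-\varphi)=0$, then $|\cos(2s-\varphi)|=|\cos\varphi|$, which is not zero for $d=2,3,4$. Hence there are $s_0,c>0$ such that
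\begin{equation}\label{bessel}
\max\bigl(|J_{d/2}(s)|,|J_{d/2}(2s)|\bigr)\ge cs^{-1/2}\qquad\text{for } s\ge s_0.
\end{equation}
The use of the two frequencies $\gamma$ and $2\gamma$ is classical; see \cite{ParSob} and the references there.

\emph{Statement (i).} Replacing $V$ by $V-v$ and $\lambda$ by $\lambda-v$, we may assume that the mean value is $0$. The new potential is bounded by $M=1+2\|V\|_\infty$. Let $\lambda=\rho^2\ge CM^{\kappa_d+\delta}$ with a large $C$, and suppose that $\lambda\notin\Spec(H)$. By Proposition~\ref{gap} and \eqref{bessel},
\begin{equation}\label{lower}
\max_{\gamma=1,2}|F_\gamma(\lambda)-F^0_\gamma(\lambda)|\ge c'\rho^{(d-1)/2}.
\end{equation}
For $d=2$ the left-hand side is $O(M)$ by \eqref{crudeeq}, which is a contradiction. For $d=3,4$ we have $M\le\rho^{1/2}$, so Theorem~\ref{asym} and \eqref{lower} give
\[
M^{4/3}\log\rho\ge c''\rho^{(13-3d)/6}.
\]
The exponent on the right is $2/3$ for $d=3$ and $1/6$ for $d=4$. This again contradicts $\rho^2\ge CM^{\kappa_d+\delta}$.

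\emph{Statement (ii).} Let $M=\|V\|_\infty\le1$. By (i) the spectrum contains $[\lambda_1,\infty)$, where $\lambda_1$ depends only on $d$.

Fix an integer $\gamma\ge s_0$. By \eqref{bessel}, $\max(|F_\gamma^0|,|F_{2\gamma}^0|)$ has a positive lower bound on $[1,\lambda_1]$. On the same interval the right-hand side of \eqref{crudeeq} is $O(M)$. So for small $M$ Proposition~\ref{gap} gives $[1,\lambda_1]\subset\Spec(H)$.

Finally, the original operator is the direct integral of the operators $H(k)=(D+ke_1)^2+V$, $|k|\le\pi$, on $(\bR/\bZ)\times\bR^{d-1}$. They are continuous in $k$ in the norm resolvent sense. Hence $\inf\Spec(H(k))$ is a continuous function with values in $\Spec(H)$. Its minimum is $\inf\Spec(H)$, and its value at $k=\pi$ is at least $\pi^2-M>1$. So the spectrum has no gaps below $1$ either. \qed

\section{Proof of Theorem~\ref{asym}}\label{s-proof}

In this section $d\in\{3,4\}$, and $\lesssim$ means an inequality with a constant depending only on $d$. We write $P=P(\lambda)$, $P_0=P_0(\lambda)$, and for $z=\lambda+iy$, $y>0$,
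\[
R=(H-z)^{-1},\qquad R_0=(H_0-z)^{-1},\qquad p(\xi)=|\xi|^2-z.
\]
Our energy resolution will be
\begin{equation}\label{eta}
\eta=M^{4/3}\rho^{-2/3}.
\end{equation}
Since $1\le M\le\rho^{1/2}$, we have
\begin{equation}\label{eta2}
\rho^{-2/3}\le\eta\le1,\qquad M^2\rho^{-1}\le\eta,\qquad M^4\rho^{-2}=\eta^3 .
\end{equation}

Fix a smooth $\chi_0\colon\bR\to[0,1]$, supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. For $\gamma\in\{0,1,2\}$ put
\[
\chi(\xi)=\chi_0(|\xi|^2/\lambda),\qquad t(\xi)=\cos(\gamma\xi_1),\qquad a=t\chi.
\]
We use the same letter for a symbol and for the corresponding function of $D$. Note that $t$ commutes with $R$. This is the only use of periodicity in this section.

\subsection{Momenta away from the energy shell}

\begin{proposition}\label{off}
$\bigl|F_\gamma(\lambda)-F^0_\gamma(\lambda)-\tau(a(P-P_0))\bigr|\lesssim M^2\rho^{d-4}$.
\end{proposition}

\begin{proof}
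Let $Q_-=P_0(\lambda/2)$ and $Q_+=1-P_0(2\lambda)$. Since $1-\chi\le Q_-+Q_+$, $Q_-P_0=Q_-$ and $Q_+P_0=0$, the left-hand side does not exceed
\[
\|(1-P)Q_-\|_2^2+\|Q_+P\|_2^2 .
\]
Differentiating $e^{-sH}(1-P)Q_-e^{sH_0}$ and $e^{-sH_0}Q_+Pe^{sH}$ with respect to $s$, we find
\begin{align*}
(1-P)Q_-&=\int_0^\infty e^{-sH}(1-P)VQ_-e^{sH_0}\,ds,\\
Q_+P&=-\int_0^\infty e^{-sH_0}Q_+VPe^{sH}\,ds .
\end{align*}
Hence $\|(1-P)Q_-\|_2\le2M\lambda^{-1}\|Q_-\|_2$ and $\|Q_+P\|_2\le M\lambda^{-1}\|P\|_2$. Both $\tau(Q_-)$ and $\tau(P)$ are $O(\rho^d)$, by Proposition~\ref{crude}.
\end{proof}

\subsection{Commutators with the resolvent}

\begin{proposition}\label{shells}
For all $\theta\in\bR^d$ and $0<y\le\rho^2$
\[
I(\theta):=|\theta|^2\int|p(\xi)|^{-2}|p(\xi+\theta)|^{-2}\,d\xi\lesssim\rho^{d-2}y^{-2}.
\]
\end{proposition}

\begin{proof}
Let $0<|\theta|\le4\rho$. On the sphere $|\xi|=r$ we have $p(\xi+\theta)=r^2+|\theta|^2+2r|\theta|u-z$, where $u$ is the cosine of the angle between $\xi$ and $\theta$. Since $d\ge3$, the distribution of $u$ has a bounded density. So the mean of $|p(\xi+\theta)|^{-2}$ over this sphere is $O\bigl((r|\theta|y)^{-1}\bigr)$, and
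\[
I(\theta)\lesssim\frac{|\theta|}{y}\int_0^\infty\frac{r^{d-2}\,dr}{(r^2-\rho^2)^2+y^2}
\lesssim\frac\rho y\Bigl(\frac{\rho^{d-3}}y+\rho^{d-5}\Bigr)\lesssim\rho^{d-2}y^{-2}.
\]
The integral converges because $d\le4$.

Let $|\theta|>4\rho$. By the symmetry $\xi\mapsto-\xi-\theta$ it is enough to integrate over the region $|\xi+\theta|\ge|\xi|$. There $|\xi+\theta|\ge|\theta|/2\ge2\rho$, and so
\[
|\theta|^2|p(\xi+\theta)|^{-2}\lesssim|\xi+\theta|^{-2}\lesssim(\rho^2+|\xi|^2)^{-1}.
\]
Therefore $I(\theta)\lesssim\rho^{d-4}y^{-1}+\rho^{d-6}\lesssim\rho^{d-2}y^{-2}$.
\end{proof}

If $\beta(\xi)$ is a Lipschitz function, then $\beta R$ and the closure of $R\beta$ are bounded operators. We denote their difference by $[\beta,R]$.

\begin{proposition}\label{comm}
Let $\beta$ have Lipschitz constant $L$. Then for $0<y\le\rho$
\[
\|[\beta,R]\|_2^2\lesssim L^2\rho^{d-2}\bigl(M^2y^{-2}+M^4y^{-4}\bigr).
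\]
\end{proposition}

\begin{proof}
First let $2M\le y\le\rho$; note that $2M\le\rho$. From $R_0=(1+R_0V)R=R(1+VR_0)$ we get
\[
(1+R_0V)[\beta,R](1+VR_0)=R_0V\beta R_0-R_0\beta VR_0 .
\]
The outer factors on the left have inverses of norm at most $2$. By \eqref{tr2} and Proposition~\ref{shells},
\begin{equation}\label{comm1}
\|[\beta,R]\|_2^2\lesssim L^2\int I(\theta)\,d\mu(\theta)\lesssim L^2M^2\rho^{d-2}y^{-2}.
\end{equation}

Now let $y<2M$. Put $z_1=\lambda+2iM$, $R_1=(H-z_1)^{-1}$ and $S=1+(z-z_1)R$. Then
\[
\|S\|\le4M/y,\qquad S^{-1}=1-(z-z_1)R_1,\qquad RS^{-1}=S^{-1}R=R_1 .
\]
Consequently $S^{-1}[\beta,R]S^{-1}=S^{-1}\beta R_1-R_1\beta S^{-1}=[\beta,R_1]$. Applying \eqref{comm1} to $R_1$ we get
\[
\|[\beta,R]\|_2^2\le\|S\|^4\|[\beta,R_1]\|_2^2\lesssim L^2M^4\rho^{d-2}y^{-4}.\qedhere
\]
\end{proof}

\subsection{The commutator identity}

Introduce the symbols
\[
b_j(\xi)=\chi(\xi)\frac{\xi_j}{|\xi|^2},\qquad\tilde a=\sum_j\partial_{\xi_j}(tb_j).
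\]
Then $\sum_j b_j\xi_j=\chi$, and each $b_j$ has Lipschitz constant $O(\rho^{-2})$. Moreover $|\tilde a|\lesssim\rho^{-1}$ and $\supp\tilde a\subset\supp\chi$.

The next identity is a relative of the $f$-sum rule. Trace identities of this type were applied to eigenvalue inequalities by E.~Harrell and J.~Stubbe \cite{HarStu} and by M.~Levitin and L.~Parnovski \cite{LevPar}.

\begin{proposition}\label{ident}
For $y>0$
\begin{equation}\label{id}
2\tau(aR^2)=\tau(\tilde aR)-\sum_j\tau\bigl(t[b_j,R][D_j,R]\bigr).
\end{equation}
\end{proposition}

\begin{proof}
The quantity
\[
\tau\bigl(\alpha_q(tb_jR)\bigr)=\tau\Bigl((tb_j)(D+q)\,\bigl((D+q)^2+V-z\bigr)^{-1}\Bigr)
\]
does not depend on $q$. The first factor is differentiable in $q$ in the trace norm, by \eqref{tr1}, and the second one in the operator norm. Differentiating with respect to $q_j$ at $q=0$ and summing over $j$, we get
\begin{equation}\label{id1}
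\tau(\tilde aR)=2\sum_j\tau(tb_jRD_jR).
\end{equation}

Next, expand
\[
[b_j,R][D_j,R]=b_jRD_jR+Rb_jRD_j-Rb_jD_jR-b_jR^2D_j .
\]
The operator $b_j$ has a finite trace norm, and $t$ commutes with all the factors. So after multiplication by $t$ each of the first two terms has the trace $\tau(tb_jRD_jR)$. Each of the last two has the trace $\tau(tb_jD_jR^2)$; for the fourth term one first inserts on the right a compactly supported function of $D$ equal to $1$ on $\supp b_j$. Summing over $j$ and using \eqref{id1} and $\sum_j tb_jD_j=a$, we obtain \eqref{id}.
\end{proof}

For a bounded symbol $f$ supported in $\supp\chi$ put
\[
g_f(z)=\tau\bigl(f(R-R_0)\bigr).
\]
We have $R-R_0=-R_0VR_0+R_0VRVR_0$. The first term contributes nothing, by \eqref{tr1} and $v=0$. Therefore, for all $y>0$,
\begin{equation}\label{rough}
|g_f(z)|\le\|R\|\,M^2\,\tau\bigl(|f|R_0^*R_0\bigr)\lesssim\|f\|_\infty M^2\rho^{d-2}y^{-2}.
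\end{equation}
The identity \eqref{id} improves this for $f=a$.

\begin{proposition}\label{res}
For $\eta\le y\le\rho$ we have $|g_a(\lambda+iy)|\lesssim\rho^{d-2}\eta/y$.
\end{proposition}

\begin{proof}
For $V=0$ the commutators in \eqref{id} vanish. Subtracting this case from the general one, we get
\[
2\partial_zg_a=g_{\tilde a}-\sum_j\tau\bigl(t[b_j,R][D_j,R]\bigr).
\]
Estimate the first term by \eqref{rough}. Estimate the sum by the Cauchy-Schwarz inequality and Proposition~\ref{comm}, with $L\lesssim\rho^{-2}$ for $b_j$ and $L=1$ for $D_j$. For $y\le\rho$ this gives
\[
|\partial_zg_a|\lesssim M^2\rho^{d-3}y^{-2}+M^4\rho^{d-4}y^{-4}.
\]
Integrate from $\lambda+iy$ to $\lambda+i\rho$, where $|g_a|\lesssim M^2\rho^{d-4}$ by \eqref{rough}. Using \eqref{eta2}, we find
\[
|g_a(\lambda+iy)|\lesssim M^2\rho^{d-3}y^{-1}+M^4\rho^{d-4}y^{-3}\lesssim\rho^{d-2}\Bigl(\frac\eta y+\frac{\eta^3}{y^3}\Bigr).\qedhere
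\]
\end{proof}

\subsection{From the resolvent to the projection}

The last step is a Tauberian argument in the spirit of \AA.~Pleijel \cite{Ple}. Let
\[
\phi(E)=\frac12+\frac1\pi\arctan\frac{\lambda-E}\eta=\frac12-\frac1\pi\int_\eta^\infty\operatorname{Re}\frac{1}{E-\lambda-iy}\,dy .
\]
The symbol $a$ is real and integrable, so $B\mapsto\tau(a1_B(H))$ is a finite real measure, and the same is true for $H_0$. By Fubini's theorem
\[
\tau\bigl(a(\phi(H)-\phi(H_0))\bigr)=-\frac1\pi\int_\eta^\infty\operatorname{Re}g_a(\lambda+iy)\,dy .
\]
Use Proposition~\ref{res} for $y\le\rho$ and \eqref{rough} for $y\ge\rho$. In view of \eqref{eta2},
\begin{equation}\label{smooth}
\bigl|\tau\bigl(a(\phi(H)-\phi(H_0))\bigr)\bigr|\lesssim\rho^{d-2}\eta\log\rho+M^2\rho^{d-3}\lesssim\rho^{d-2}\eta\log\rho .
\end{equation}

It remains to replace $\phi$ by the step function. We have
\[
|1_{(-\infty,\lambda]}(E)-\phi(E)|\le\min\Bigl(\frac12,\frac{\eta}{\pi|E-\lambda|}\Bigr)\le\int_\eta^\infty\frac{\eta\,dy}{(E-\lambda)^2+y^2}.
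\]
Since $|a|\le\chi$, the measure $\tau(a1_B(H))$ is dominated by the positive measure $\tau(\chi1_B(H))$. Therefore
\begin{equation}\label{taub}
\bigl|\tau\bigl(a(P-\phi(H))\bigr)\bigr|\le\eta\int_\eta^\infty\operatorname{Im}\tau\bigl(\chi R(\lambda+iy)\bigr)\,\frac{dy}y .
\end{equation}

By \eqref{tr1}, $\operatorname{Im}\tau(\chi R_0)\lesssim\rho^{d-2}$. Proposition~\ref{res} with $\gamma=0$, together with \eqref{rough} for $y\ge\rho$, gives $|g_\chi|\lesssim\rho^{d-2}$ for all $y\ge\eta$. Also $|\tau(\chi R)|\le\tau(\chi)/y\lesssim\rho^d/y$. Thus
\[
\operatorname{Im}\tau\bigl(\chi R(\lambda+iy)\bigr)\lesssim\min(\rho^{d-2},\rho^d/y)\qquad\text{for } y\ge\eta,
\]
and the right-hand side of \eqref{taub} is $O(\rho^{d-2}\eta\log\rho)$. The same bound holds with $H_0$ and $P_0$ in place of $H$ and $P$.

Combining these bounds with \eqref{smooth} and Proposition~\ref{off}, we conclude that
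\[
|F_\gamma(\lambda)-F_\gamma^0(\lambda)|\lesssim\rho^{d-2}\eta\log\rho=M^{4/3}\rho^{d-8/3}\log\rho .
\]
This is \eqref{asymp}. \qed

\section{Discussion}\label{s-disc}

\subsection{Higher dimensions}

The remainder $\rho^{d-8/3}\log\rho$ is smaller than the main term $\rho^{(d-1)/2}$ only for $d<13/3$. The exponent comes from the factor $y^{-4}$ in Proposition~\ref{comm}, where we passed from $y=2M$ to smaller $y$ using nothing but the norm of the resolvent. We do not know whether Theorem~\ref{main} holds for $d\ge5$, even for potentials with all derivatives bounded.

\subsection{Condition \eqref{per}}

The proof of Proposition~\ref{hull} does not use periodicity. Hence $\Spec(H)$ contains a half-line as soon as \emph{one} weak-$*$ limit of translates of $V$ has a non-zero period. For example, it is enough that \eqref{per} holds, with the same $\ell e$, on a sequence of balls of radii tending to infinity. Outside these balls $V$ may be any bounded function.

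\subsection{Quasicrystals without periods}

The planar Penrose tiling and icosahedral quasicrystals have only approximate periods. The corresponding translations do not commute with $H$, and the proof of Proposition~\ref{gap} breaks down. For these structures the existence of a half-line in the spectrum remains open. The examples of \cite{DFG1} show that a proof would have to use more than almost periodicity.

\end{document}
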